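\documentclass[12pt, leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{Lem}[theorem]{Lemma}
\newtheorem{Cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\diff}{\mathrm{Diff}^{1}(M)}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\ep}{\epsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\te}{\tilde{e}}
\newcommand{\rem}{\medskip \noindent \textbf{Remark: }}

\title[A solvable group with no faithful $C^1$ action]{A torsion-free solvable group with no faithful $C^1$ action on any compact manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a finitely presented, bi-orderable, solvable group of derived length three that has no faithful $C^1$ action on any compact manifold, of any dimension. Neither the derived length nor the regularity can be lowered: finitely generated torsion-free metabelian groups always act, and our group acts faithfully by bi-Lipschitz homeomorphisms on every compact manifold of positive dimension.
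\end{abstract}

\section{Introduction}

It is hard to show that a group has no faithful action by diffeomorphisms on a compact manifold when the manifold and its dimension are left free. Torsion provides one obstruction: by a theorem of Mann and Su \cite{mannsu}, the group $(\Z/p\Z) \wr \Z$ has no such action. For this reason Fisher and Silberman \cite{fs} posed the problem of finding \emph{torsion-free} groups that do not act on compact manifolds, and they solved it for volume-preserving actions using a strengthening of property (T). Without an invariant volume, examples follow from the work on Zimmer's conjecture by Brown, Fisher and Hurtado \cite{bfh} and, in class $C^1$, by Brown, Damjanovi\'c and Zhang \cite{bdz}. It suffices to take a torsion-free group containing cocompact lattices of simple Lie groups of unbounded rank. All of these groups are far from amenable.

For torsion-free solvable groups, the known obstructions restrict either the dimension or the size of the action. On the interval, Thurston \cite{thurston} showed that groups of orientation-preserving $C^1$ diffeomorphisms are locally indicable. Navas \cite{navas} showed that this is not the only obstruction, and Bonatti, Monteverde, Navas and Rivas \cite{bmnr} found solvable examples. K.~Mann \cite[\S 5.3]{mann} pointed out that examples like those of Navas might become smoothable in higher dimension, and asked for finitely generated groups whose regularity is bounded on all manifolds at once. The recent groups of prescribed critical regularity of Escayola and Nyberg-Brodda \cite{enb} concern a fixed sphere or projective space, and contain higher rank lattices. In arbitrary dimension, McCarthy \cite{mccarthy} proved that hyperbolic abelian-by-cyclic groups have no faithful actions $C^1$ close to the trivial one, and Bonatti, Kim, Koberda and Triestino \cite{bkkt} extended this to other semidirect products. McCarthy's groups do act faithfully on compact manifolds once closeness is dropped. Indeed, every finitely generated torsion-free metabelian group is linear over $\mathbb{C}$, by Remeslennikov \cite{remes} and Levich \cite{levich}, and so acts faithfully and analytically on a projective space.

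This leaves the question of whether every finitely generated torsion-free solvable group, or even every such amenable group, acts faithfully by diffeomorphisms on some compact manifold. As far as we know it has been open in every regularity. We show that the answer is no, already in derived length three and in class $C^1$.

The example is a quotient of a matrix group of the kind introduced by Abels \cite{abels}. Let
$$R = \Z[u, u^{-1}, (1+u)^{-1}] \subset \Z((u)), \qquad Q = \langle u, 1+u \rangle \cong \Z^2,$$
so that $Q$ is a group of units of $R$. On the field $\mathbb{Q}(v)$ of rational functions, let $a$, $b$ and $v$ denote multiplication by $2$, $3$ and $v$, and let
$$(\sigma \phi)(v) = (1+v)\,\phi(2v).$$
Then $\sigma v \sigma^{-1} = av$, and the group $P = \langle a, b, v, \sigma \rangle$ is the product of the integer Heisenberg group with $\Z$. Let $E \subset \mathbb{Q}(v)$ be the additive group spanned by the $P$-orbit of $1$. Let $F \subset E((u))$ be the $R$-module generated by $E$, on which $P$ acts coefficientwise, and put $F_+ = F \cap uE[[u]]$. Consider the groups
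$$N = \begin{pmatrix} 1 & R & F & F \\ 0 & 1 & F & F \\ 0 & 0 & 1 & R \\ 0 & 0 & 0 & 1 \end{pmatrix}, \qquad T = P \times \langle 1+u \rangle \times Q \times Q.$$
An element $(\pi, d_1, d_2, d_3)$ of $T$ acts on $N$ by multiplying the $(i,j)$ entry by $d_i/d_j$, where $d_4 = 1$, and applying $\pi$ to the four entries in $F$. Write $e_{ij}(\cdot)$ for the elementary matrices. The subgroup $e_{14}(F_+)$ is central in $N$ and invariant under $T$, and we define
$$\Gamma = (N \rtimes T)/e_{14}(F_+).$$

Throughout, $M$ is a compact smooth manifold of dimension $d \geq 1$, which may have boundary and need not be connected. We embed $M$ in some $\R^\ell$, write $\| \cdot \|$ for the Euclidean norm and the associated operator norms, and write $\Lip(g)$ for the Lipschitz constant of $g \in \diff$ in the Euclidean distance. Commutators are $[g,h] = ghg^{-1}h^{-1}$.

\begin{theorem}
\label{thm.main}
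The group $\Gamma$ is finitely presented, bi-orderable (in particular torsion-free), and solvable of derived length three. The element $z = e_{14}(1)$ has infinite order in $\Gamma$, but its image under any homomorphism $\Gamma \to \diff$, with $M$ compact, has finite order. In particular, $\Gamma$ has no faithful $C^1$ action on any compact manifold.
\end{theorem}

\rem A nontrivial finitely generated solvable group has a nontrivial cyclic quotient, so it is only faithful actions that can be excluded. By \cite{remes, levich}, three is the least possible derived length. Since $M$ may be disconnected, inducing actions shows that the last assertion also holds for each subgroup of finite index in $\Gamma$.
\medskip

The regularity is optimal as well. The following corollary gives a solvable example for the $C^0$ case of Mann's question, in its version for faithful actions.

\begin{Cor}
\label{cor.lip}
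The group $\Gamma$ acts faithfully by bi-Lipschitz homeomorphisms on every compact manifold of positive dimension. Hence a single finitely presented solvable group embeds in all of their homeomorphism groups and in none of their $C^1$ diffeomorphism groups.
\end{Cor}

The proof uses only a few relations of $\Gamma$. Given elements $t, x, y$ of a group, put
$$x_i = t^i x t^{-i}, \qquad y_i = t^i y t^{-i}, \qquad z = [x,y], \qquad H = \langle t,x,y \rangle.$$
We call $(t,x,y)$ a \emph{Heisenberg triple} if $H$ is amenable, $z$ is central in $H$, and
$$[x_i,x_j] = [y_i,y_j] = 1 \ \text{ for all } i,j, \qquad [x_i,y_j] = 1 \ \text{ for } i<j.$$

\begin{theorem}
\label{thm.fix}
If $(t,x,y)$ is a Heisenberg triple in $\diff$, then there is an integer $J \geq 1$ such that every $H$-invariant Borel probability measure on $M$ is concentrated on $\Fix(z^J)$.
\end{theorem}

\begin{theorem}
\label{thm.crit}
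Let $(t,x,y)$ be a Heisenberg triple in $\diff$, and let $a,b \in \diff$ be commuting elements with $aza^{-1} = z^2$ and $bzb^{-1} = z^3$. Suppose that $H$ centralizes every conjugate of $z$ under $\langle a,b \rangle$, and that $\Lip(a^{\pm n})^{1/n} \to 1$ as $n \to \infty$. Then $z$ has finite order.
\end{theorem}

For volume-preserving actions Theorem \ref{thm.fix} is enough, and it gives a much smaller example. Let $\Delta$ be the extension, by the shift $\tau$, of the group $\big(\bigoplus_{\Z} \Z\big) \times \Z$ with the law
$$(\alpha, n)(\alpha', n') = \Big(\alpha + \alpha',\ n + n' + \sum_i \alpha_i \alpha'_{i+1}\Big).$$
This is a two-generator, torsion-free central extension of $\Z \wr \Z$, of the type studied by P.~Hall \cite{hall}.

\begin{Cor}
\label{cor.vol}
No faithful $C^1$ action of $\Delta$ on a compact manifold preserves a probability measure of full support.
\end{Cor}

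\section{Preliminary Tools}

Cutting $\R^\ell$ into cubes shows that, for $0 < r \leq 1$, the manifold $M$ can be partitioned into at most $C_M r^{-\ell}$ sets of diameter at most $r$, with $C_M$ independent of $r$. We refer to these sets as \emph{cells}. The $C^1$ hypothesis will often be used through the next lemma.

\begin{Lem}
\label{lem.secant}
Let $p_n \neq q_n$ be points of $M$ converging to the same point $p$. After passing to a subsequence, there is a unit vector $\omega \in T_pM$ such that for every $C^1$ map $g : M \to \R^\ell$,
$$\frac{g(q_n) - g(p_n)}{\| q_n - p_n \|} \longrightarrow D_pg(\omega).$$
\end{Lem}

\begin{proof}
Parametrize a neighborhood of $p = \varphi(0)$ by a map $\varphi$ defined on a ball or half-ball, and write $p_n = \varphi(p_n')$ and $q_n = \varphi(q_n')$. We may assume that $(q_n' - p_n')/\|q_n' - p_n'\|$ converges to some $\omega'$. Integrating along the segment from $p_n'$ to $q_n'$ shows that $(g(q_n) - g(p_n))/\|q_n' - p_n'\|$ tends to $D_0(g \circ \varphi)\omega'$. This applies in particular to the inclusion of $M$, and we take $\omega = D_0\varphi(\omega')/\|D_0\varphi(\omega')\|$.
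\end{proof}

By compactness, it follows that each $g \in \diff$ is Lipschitz, and that there is $\rho > 0$, depending on $g$, with
\begin{equation}
\label{eq.local}
\| gq - gp \| \leq 2 \| D_pg \| \, \| q-p \| \quad \text{whenever } \| q-p \| \leq \rho.
\end{equation}
Note also that $\|D_pg\| \leq \Lip(g)$. We need the standard fact that products of triangular matrices grow no faster than their diagonals.

\begin{Lem}
\label{lem.triang}
Let $A_0, A_1, \dots$ be invertible upper triangular $d \times d$ matrices, with $A_n$ and $A_n^{-1}$ uniformly bounded. Suppose that for each $j$ the averages $\frac1n \sum_{i<n} \log |(A_i)_{jj}|$ converge to a limit in $[-\lambda, \lambda]$. Then
$$\limsup_{n \to \infty} \frac1n \log \| (A_{n-1} \cdots A_0)^{\pm 1} \| \leq \lambda.$$
\end{Lem}

\begin{proof}
Given $\ep > 0$, there is $C$ such that for $0 \leq n_1 \leq n_2 \leq n$ and all $j$, the product of the numbers $|(A_i)_{jj}|$ over $n_1 \leq i < n_2$ and its reciprocal are at most $Ce^{\lambda(n_2-n_1) + \ep n}$. An entry of $A_{n-1} \cdots A_0$ is a sum of at most $(n+1)^d$ terms. Each term consists of at most $d$ such products, over disjoint ranges, and at most $d-1$ off-diagonal entries. So the entry is $O(n^d e^{(\lambda + d\ep)n})$. The same argument applies to $A_0^{-1} \cdots A_{n-1}^{-1}$.
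\end{proof}

We quote two classical results from dynamics: the random ergodic theorem \cite{kakutani}, and the theorem on sets invariant under $\times 2$ and $\times 3$ \cite[Theorem IV.1]{furstenberg}.

\begin{Lem}[Kakutani]
\label{lem.kakutani}
Let a group act ergodically on a standard probability space, preserving the measure. Let $g_0, g_1, \dots$ be independent and uniformly distributed in a finite family that generates the group. Then the map $(g_0, g_1, \dots; \xi) \mapsto (g_1, g_2, \dots; g_0\xi)$ is ergodic for the product measure.
\end{Lem}

\begin{Lem}[Furstenberg]
\label{lem.furst}
A closed subset of the unit circle that is mapped into itself by $\zeta \mapsto \zeta^2$ and by $\zeta \mapsto \zeta^3$ is either finite or the whole circle.
\end{Lem}

The last tool is a form of Baumslag's device \cite{baumslag} for deducing infinitely many commutation relations from finitely many. Call a family $(B_\xi)_{\xi \in \Z^2}$ of subgroups of a group \emph{triangular} if, for every $\xi$, each of $B_\xi$, $B_{\xi + (1,0)}$, $B_{\xi + (0,1)}$ lies in the subgroup generated by the other two.

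\begin{Lem}[Baumslag]
\label{lem.baum}
Let $(B_\xi)$ and $(B'_\xi)$ be triangular. If $B_\xi$ commutes with $B'_\xi$ and $B'_{\xi + (1,0)}$ for all $\xi$, then $B_\xi$ commutes with $B'_{\xi'}$ for all $\xi$ and $\xi'$.
\end{Lem}

\begin{proof}
Let $\mathcal{D}$ be the set of $\delta \in \Z^2$ such that $B_\xi$ commutes with $B'_{\xi + \delta}$ for all $\xi$, and let $V = \{(0,0), (1,0), (0,1)\}$. If two vertices of a triangle $\delta + V$ are in $\mathcal{D}$, so is the third, because $(B'_\xi)$ is triangular. The same holds for $\delta - V$, because $(B_\xi)$ is triangular. These triangles tile the plane and $\mathcal{D}$ contains both ends of one edge, so $\mathcal{D} = \Z^2$.
\end{proof}

\section{Overview of Proof of Theorem \ref{thm.main}}

In $\Gamma$, the elements $x = e_{12}(1)$ and $y = e_{24}(1)$ belong to a Heisenberg triple with $[x,y] = z$. The element $a$ conjugates $z$ to $z^2$. It is distorted, so in any $C^1$ action its derivatives grow subexponentially. The argument then has three parts.

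First we produce periodic points of $z$. There are $(2m+1)^n$ products of $x_0, \dots, x_{n-1}$ with exponents at most $m$ in absolute value. Amenability implies that, near a typical point of an invariant measure, most of them distort distances by at most $e^{Cn}$, where $C$ \emph{does not depend on $m$}. For large $m$, many of them must therefore send the point to almost the same place, and their quotients almost fix it. The same holds for the $y_i$. We find a product of $x_i$'s and a product of $y_i$'s, both almost fixing the point, whose ranges of indices meet in exactly one place. Their commutator is a bounded, nonzero power of $z$. The passage to the flag bundle used here is a simple case of Zimmer's reduction of cocycles of amenable groups \cite{zimmer}. Pigeonhole arguments against slow growth of derivatives also appear in the work of Hurtado, Kocsard and Rodr\'iguez Hertz \cite{hkr}.

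Second, we show that some power $f$ of $z$ has identity derivative on the fixed set $\Lambda$ obtained in this way. This is the only real use of the relation $bzb^{-1} = z^3$.

Third, we compare displacements along orbits of $A = a^s$, where $AfA^{-1} = f^K$ and $K = 2^s$. Where $f$ is $C^1$ close to the identity, displacements almost add, as in the work of Thurston \cite{thurston} and Bonatti \cite{bonatti}. Informally, at $r = Aq$,
$$K \| fr - r \| \approx \| f^K r - r \| = \| Afq - Aq \| \leq \Lip(A) \, \| fq - q \|.$$
This comparison is due to McCarthy \cite{mccarthy}, and it is used near the endpoints of an interval in \cite{bmnr}. In our setting $f$ is close to the identity only near $\Lambda$, and orbits of $A$ may drift far from $\Lambda$. A connectedness argument shows that the comparison remains valid along them. Consequently the roots $A^{-n}fA^n$ of $f$ tend to the identity exponentially fast near $\Lambda$. The set where this happens is open and invariant under $H$, and the first part forces it to be all of $M$. Conjugating back gives $f = id$.

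Compactness of $M$ cannot be dropped, since $\Gamma$ acts freely on the universal cover of a closed $4$-manifold with fundamental group $\Gamma$.

\section{Periodic Points of $z$}

In this section we prove Theorem \ref{thm.fix}. Let $(t,x,y)$ be a Heisenberg triple in $\diff$, and set
$$\lambda = \log \max \{ \Lip(t), \Lip(t^{-1}) \} \geq 0, \qquad \kappa = \lambda + 1.$$
Fix an integer $m \geq 1$ with $\log(2m+1) > 80 \ell \kappa$, and put $J = (4m^2)!$. Let $\mu$ be an $H$-invariant Borel probability measure.

Let $\Omega_n = \{-m, \dots, m\}^n$, and let $\mathbb{E}$ denote the average over $k = (k_0, \dots, k_{n-1}) \in \Omega_n$. Define
\begin{equation}
\label{eq.words}
g_x(k) = (t^{-1}x^{k_{n-1}}) \cdots (t^{-1}x^{k_0}) = t^{-n} \prod_{i=0}^{n-1} x_i^{k_i},
\end{equation}
and define $g_y(k)$ in the same way. For $g \in \diff$ and $p \in M$, write
$$\beta(g,p) = 2 \max \{ \| D_pg \|, \| (D_pg)^{-1} \| \} \geq 2.$$

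\begin{Lem}
\label{lem.growth}
We have
$$\limsup_{n \to \infty} \frac1n \int \mathbb{E} \log \beta(g_x(k), p) \, d\mu(p) \leq \lambda,$$
and likewise for $g_y$.
\end{Lem}

\begin{proof}
The group $H$ acts by homeomorphisms on the compact bundle of complete flags in $TM$. The probability measures on this bundle that project to $\mu$ form a nonempty, compact, convex, invariant set. By amenability one of them, $\nu$, is invariant.

A flag $\xi$ over $p$ determines an orthonormal basis of $T_pM$ up to signs. In the bases given by $\xi$ and $g\xi$, the matrix of $D_pg$ is upper triangular. Let $c_j(g,\xi)$ be the logarithm of the absolute value of its $j$th diagonal entry. This is continuous in $\xi$, and
$$c_j(gh, \xi) = c_j(g, h\xi) + c_j(h, \xi), \qquad |c_j(t, \xi)| \leq \lambda.$$
Let $\nu'$ be an ergodic component of $\nu$ for the group $\langle t,x \rangle$, which is generated by the elements $t^{-1}x^i$ with $|i| \leq m$. Then $\chi_j(g) = \int c_j(g,\xi) \, d\nu'(\xi)$ is a homomorphism $\langle t,x \rangle \to \R$. The average of $\chi_j(t^{-1}x^i)$ over $|i| \leq m$ is therefore $-\chi_j(t)$, which lies in $[-\lambda, \lambda]$.

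Take $k_0, k_1, \dots$ independent and uniform in $\{-m, \dots, m\}$. By Lemma \ref{lem.kakutani} and Birkhoff's theorem, $\frac1n c_j(g_x(k_0, \dots, k_{n-1}), \xi)$ converges to $-\chi_j(t)$ almost surely, for $\nu'$-almost every $\xi$. By Lemma \ref{lem.triang}, the upper limit of $\frac1n \log \beta(g_x(k_0, \dots, k_{n-1}), p)$ is then at most $\lambda$. This holds for almost every component, hence almost surely for $\mu$-almost every $p$. These functions are uniformly bounded, so Fatou's lemma finishes the proof.
\end{proof}

We next turn this into an estimate on small balls. Using Lemma \ref{lem.growth}, fix $s \geq 1$ such that, for $n = s$, both integrals in the lemma are at most $\kappa s$. Then fix $0 < \rho \leq 1$ such that \eqref{eq.local} holds for the finitely many maps $g_x(k)^{\pm 1}$ and $g_y(k)^{\pm 1}$ with $k \in \Omega_s$.

For $\Theta \geq 1$, say that $g$ is \emph{$\Theta$-controlled at $p$} if
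$$\| gq - gp \| \leq \Theta \| q-p \| \quad \text{whenever } \| q-p \| \leq \rho/\Theta,$$
and the same holds for $g^{-1}$ at the point $gp$. This property is preserved when $\Theta$ is increased. If $g$ is $\Theta$-controlled at $p$ and $g'$ is $\Theta'$-controlled at $gp$, then $g'g$ is $\Theta\Theta'$-controlled at $p$. By the choice of $\rho$, each $g = g_x(k)$ or $g_y(k)$ with $k \in \Omega_s$ is $\beta(g,p)$-controlled at every point $p$.

\begin{Lem}
\label{lem.control}
Let $n$ be a multiple of $s$ and let $\Theta = e^{8\kappa n}$. There is a Borel set $G_n \subset M$ with $\mu(G_n) \geq 1/2$ such that, for each $p \in G_n$, the map $g_x(k)$ is $\Theta$-controlled at $p$ for at least half of the $k \in \Omega_n$, and the same is true of $g_y(k)$.
\end{Lem}

\begin{proof}
Cut the word \eqref{eq.words} into $n/s$ blocks of $s$ factors each. Let $\beta_x(k,p)$ be the product, over the blocks $g$, of $\beta(g,p')$, where $p'$ is the image of $p$ under the blocks applied before $g$. Then $g_x(k)$ is $\beta_x(k,p)$-controlled at $p$. Define $\beta_y(k,p)$ similarly. Since $\mu$ is invariant, the choice of $s$ gives
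$$\int \mathbb{E} \big( \log \beta_x(k,p) + \log \beta_y(k,p) \big) \, d\mu(p) \leq 2\kappa n.$$
Let $G_n$ be the set where the integrand is at most $4\kappa n$. All the logarithms are nonnegative, so both assertions follow from Markov's inequality.
\end{proof}

\begin{Lem}
\label{lem.return}
Let $n$ be a sufficiently large multiple of $s$, and let $p \in G_n$. There are a point $q \in M$ and an integer $j$ with $1 \leq |j| \leq 4m^2$ such that $q$ and $z^jq$ are both within $2\Theta^{-2}$ of $p$.
\end{Lem}

\begin{proof}
Partition $M$ into at most $C_M\rho^{-\ell} e^{40 \ell \kappa n}$ cells of diameter at most $\rho\Theta^{-5}$. By Lemma \ref{lem.control} and the choice of $m$, for large $n$ there is a set $S_x \subset \Omega_n$ with
$$|S_x| \geq \frac{(2m+1)^n}{2C_M\rho^{-\ell} e^{40 \ell \kappa n}} > (2m+1)^{n/2}$$
such that, for $k \in S_x$, the maps $g_x(k)$ are all $\Theta$-controlled at $p$ and all send $p$ into the same cell. Choose $S_y$ in the same way for $g_y$.

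Let $k, k' \in S_x$, and put $h = g_x(k')^{-1}g_x(k) = \prod_i x_i^{k_i - k_i'}$. If $\| q-p \| \leq \rho\Theta^{-4}$, then
$$\| g_x(k)q - g_x(k')p \| \leq \Theta \| q-p \| + \rho\Theta^{-5} \leq \rho/\Theta.$$
Applying $g_x(k')^{-1}$, we obtain
\begin{equation}
\label{eq.return}
\| hq - p \| \leq \Theta^2 \| q-p \| + \rho\Theta^{-4}.
\end{equation}
The same estimate holds for any element $h'$ formed in this way from $S_y$. Taking $q = p$, we see that $hp$ and $h'p$ are within $\rho\Theta^{-4}$ of $p$. A second use of \eqref{eq.return} shows that $hh'p$ and $h'hp$ are within $2\Theta^{-2}$ of $p$.

It remains to choose $h$ and $h'$. Let $I_x$ be the set of indices that occur as the \emph{last} coordinate in which two distinct elements of $S_x$ differ. An element of $S_x$ is determined by its coordinates in $I_x$, so $|S_x| \leq (2m+1)^{|I_x|}$ and $|I_x| > n/2$. In the same way, more than $n/2$ indices occur as the \emph{first} coordinate in which two distinct elements of $S_y$ differ. Some index $i$ is of both kinds. We can therefore take
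$$h = h_- x_i^{\alpha}, \qquad h' = y_i^{\alpha'} h'_+, \qquad 1 \leq |\alpha|, |\alpha'| \leq 2m,$$
with $h_- \in \langle x_0, \dots, x_{i-1} \rangle$ and $h'_+ \in \langle y_{i+1}, \dots, y_{n-1} \rangle$. Now $h_-$ commutes with $y_i$ and $h'_+$, the element $h'_+$ commutes with $x_i$, and $[x_i,y_i] = z$ is central. Hence $hh' = z^{\alpha\alpha'}h'h$. Take $q = h'hp$ and $j = \alpha\alpha'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.fix}]
The points that lie in infinitely many $G_n$ form a set of measure at least $1/2$. Let $p$ be such a point. Lemma \ref{lem.return} gives a sequence $q_n \to p$ with $z^jq_n \to p$, where after passing to a subsequence $j$ is fixed and $1 \leq |j| \leq 4m^2$. So $z^Jp = p$. Thus $\mu(\Fix(z^J)) \geq 1/2$ for every invariant probability measure $\mu$, and $J$ does not depend on $\mu$.

Since $z$ is central, the complement of $\Fix(z^J)$ is $H$-invariant. If it had positive measure for some invariant $\mu$, the normalized restriction of $\mu$ to it would contradict what we have just shown.
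\end{proof}

\section{Displacement Along Orbits of $a$}

We now assume the hypotheses of Theorem \ref{thm.crit}, and make a new choice of constants. Since $\Lip(a^{\pm n})$ grows subexponentially, we can fix $s \geq 1$ so that
$$A = a^s, \qquad K = 2^s, \qquad L = \max\{ \Lip(A), \Lip(A^{-1}) \} \geq 1$$
satisfy
\begin{equation}
\label{eq.K}
K > 3L^3, \qquad K > 2dL^\ell.
\end{equation}

Let $w = z^J$, with $J$ from Theorem \ref{thm.fix}, and put $w_n = (ab)^{-n}w(ab)^n$ for $n \geq 0$. Then $w_{n+1}^6 = w_n$, so $W = \bigcup_n \langle w_n \rangle$ is an abelian group, normalized by $ab$. Conjugation by $a$ and by $b$ raises each element of $W$ to the power $2$ and $3$ respectively. It follows that $a$ and $b$ both normalize $W$. They therefore also normalize the centralizer $\mathcal{Z}$ of $W$ in $\diff$, and they preserve the compact set
$$\Lambda = \Fix(W) = \bigcap_n \Fix(w_n).$$
By hypothesis, $H \subset \mathcal{Z}$.

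\begin{Lem}
\label{lem.meet}
Every nonempty closed $\mathcal{Z}$-invariant set $Y \subset M$ meets $\Lambda$.
\end{Lem}

\begin{proof}
The set $(ab)^nY$ is $\mathcal{Z}$-invariant, so it carries an invariant probability measure for the amenable group $H$. By Theorem \ref{thm.fix} it meets $\Fix(w)$. Thus $Y \cap \Fix(w_n)$ is nonempty for all $n$, and these compact sets are nested.
\end{proof}

In particular $\Lambda$ is nonempty. We next examine derivatives along $\Lambda$.

\begin{Lem}
\label{lem.deriv}
There is a positive power $f$ of $w$ with $D_pf = I$ for all $p \in \Lambda$.
\end{Lem}

\begin{proof}
Let $\Sigma$ be the set of all complex eigenvalues of the maps $D_pw$, $p \in \Lambda$. It is a compact subset of $\mathbb{C} \setminus \{0\}$. For $p \in \Lambda$, the maps $D_{a^{-1}p}w$ and $D_{b^{-1}p}w$ are conjugate to $(D_pw)^2$ and $(D_pw)^3$. So $\Sigma$ is closed under squaring and cubing, and by compactness it lies in the unit circle.

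Suppose that $\Sigma$ is the whole circle. Divide the circle into $K$ equal half-open arcs, starting at $1$. The \emph{itinerary} of $\zeta$ is the list of the arcs containing $\zeta, \zeta^K, \dots, \zeta^{K^{n-1}}$. All $K^n$ itineraries occur. Choose $0 < r \leq 1$ so that, whenever $p,p' \in \Lambda$ are within $r$ of each other, each eigenvalue of $D_pw$ is at an angle less than $\pi/K$ from an eigenvalue of $D_{p'}w$. Partition $M$ into at most $C_Mr^{-\ell}L^{\ell n}$ cells of diameter at most $rL^{-n}$.

Fix a cell that meets $\Lambda$, and a point $p' \in \Lambda$ in it. Let $\zeta$ be an eigenvalue of $D_pw$ for any $p \in \Lambda$ in this cell. For $0 \leq i < n$, the number $\zeta^{K^i}$ is an eigenvalue at $A^{-i}p$, and this point is within $r$ of $A^{-i}p'$. So $\zeta^{K^i}$ lies in one of at most $2d$ arcs, which depend only on $p'$ and $i$. Each cell thus accounts for at most $(2d)^n$ itineraries, and
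$$K^n \leq C_Mr^{-\ell}(2dL^\ell)^n.$$
For large $n$ this contradicts \eqref{eq.K}.

By Lemma \ref{lem.furst}, $\Sigma$ is finite. Being closed under squaring, it consists of roots of unity. Choose a positive power $f$ of $w$ such that $D_pf$ is unipotent for all $p \in \Lambda$. The nilpotent logarithm $X(p) = \log D_pf$ is continuous on $\Lambda$. Since $AfA^{-1} = f^K$, the derivative of $A$ conjugates $X(A^{-1}p)$ to $KX(p)$, and so
$$K \| X(p) \| \leq L^2 \| X(A^{-1}p) \|.$$
Evaluating this where $\| X \|$ is largest, and using $K > L^2$, gives $X = 0$.
\end{proof}

Fix this $f$. We measure its distance from the identity at $q \in M$ by the continuous functions
$$\delta(q) = \| fq - q \|, \qquad \delta'(q) = \| D_qf - \iota_q \|,$$
where $D_qf$ is regarded as a map $T_qM \to \R^\ell$ and $\iota_q$ is the inclusion. Both vanish on $\Lambda$. Choose $\eta > 0$ so that every endomorphism $\Phi$ of a Euclidean space with $\| \Phi - I \| \leq \eta$ satisfies $\| \Phi^i - I \| \leq 1/2$ for $0 \leq i < K$. For such $\Phi$ and every vector $\omega$,
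\begin{equation}
\label{eq.sum}
\| (I + \Phi + \dots + \Phi^{K-1})\omega \| \geq \frac{K}{2} \| \omega \|.
\end{equation}
Finally, let
$$\mathcal{O}_\ep = \{ q \in M : \delta(q) \leq \ep, \ \delta'(q) \leq \eta \}.$$
The next lemma is a pointwise version of McCarthy's displacement estimate \cite[\S 4]{mccarthy}, together with a companion estimate for the derivative.

\begin{Lem}
\label{lem.step}
There is $\ep > 0$ such that, if $q$ and $Aq$ both lie in $\mathcal{O}_\ep$, then
$$\delta(Aq) \leq \frac{3L}{K}\,\delta(q) \qquad \text{and} \qquad \delta'(Aq) < \eta.$$
\end{Lem}

\begin{proof}
Otherwise there are points $q_n$ and $r_n = Aq_n$ in $\mathcal{O}_{1/n}$ for which one of the two inequalities fails. We may assume $q_n \to p$. Then $f$ fixes $p$ and $Ap$, and both $D_pf$ and $\Phi = D_{Ap}f$ are within $\eta$ of the identity. Since $f^K = AfA^{-1}$,
$$(I + \Phi + \dots + \Phi^{K-1})(\Phi - I) = \Phi^K - I = D_pA\,(D_pf - I)\,(D_pA)^{-1}.$$
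By \eqref{eq.sum}, $\| \Phi - I \| \leq 2L^2\eta/K < \eta$. So $\delta'(r_n) < \eta$ for large $n$, and it is the first inequality that fails:
$$\delta(r_n) > \frac{3L}{K}\,\delta(q_n) \geq 0.$$
Apply Lemma \ref{lem.secant} to the pairs $r_n \neq fr_n$. Along a subsequence, for some unit vector $\omega$,
$$\frac{f^Kr_n - r_n}{\delta(r_n)} = \sum_{i=0}^{K-1} \frac{f^i(fr_n) - f^i(r_n)}{\delta(r_n)} \longrightarrow (I + \Phi + \dots + \Phi^{K-1})\omega.$$
The limit has norm at least $K/2$. On the other hand,
$$\| f^Kr_n - r_n \| = \| Afq_n - Aq_n \| \leq L\,\delta(q_n) < \frac{K}{3}\,\delta(r_n),$$
a contradiction.
\end{proof}

Fix such an $\ep$ and write $\mathcal{O} = \mathcal{O}_\ep$. Lemma \ref{lem.step} assumes that $Aq$ is in $\mathcal{O}$, so it cannot be iterated as it stands. Connectedness removes this assumption near $\Lambda$.

\begin{Lem}
\label{lem.orbit}
Each $p \in \Lambda$ has a neighborhood $V$ such that $\delta(A^nq) \leq \ep\,(3L/K)^n$ for all $q \in V$ and all $n \geq 0$.
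\end{Lem}

\begin{proof}
Let $V \subset \mathcal{O}$ be a connected open neighborhood of $p$. We show by induction that $A^nV \subset \mathcal{O}$. Assume this for $n$. The set $\mathcal{O} \cap A^{n+1}V$ is closed in $A^{n+1}V$, and it contains $A^{n+1}p \in \Lambda$. At each of its points, Lemma \ref{lem.step} gives $\delta \leq 3L\ep/K < \ep$ and $\delta' < \eta$, so it is also open. It is therefore all of the connected set $A^{n+1}V$. The estimate now follows by applying Lemma \ref{lem.step} along the orbit of $q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.crit}]
Let $f_n = A^{-n}fA^n \in W$ and $\theta = 3L^2/K$. By \eqref{eq.K}, $L\theta < 1$. Let $U$ be the set of points having a neighborhood $V$ with
$$\sup_{n \geq 0} \ \sup_{q \in V} \ \theta^{-n} \| f_nq - q \| < \infty.$$
This set is open. It contains $\Lambda$, by Lemma \ref{lem.orbit} and the inequality $\| f_nq - q \| \leq L^n \delta(A^nq)$. It is $\mathcal{Z}$-invariant, because for $g \in \mathcal{Z}$,
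$$\| f_ngq - gq \| = \| gf_nq - gq \| \leq \Lip(g) \| f_nq - q \|.$$
Its complement is closed, $\mathcal{Z}$-invariant and disjoint from $\Lambda$, hence empty by Lemma \ref{lem.meet}.

By compactness, there is $C$ with $\| f_nq - q \| \leq C\theta^n$ for all $q \in M$ and $n \geq 0$. Since $f = A^nf_nA^{-n}$,
$$\max_M \delta \leq C(L\theta)^n \longrightarrow 0.$$
So $f = id$, and $f$ is a positive power of $z$.
\end{proof}

\section{The Group $\Gamma$}

This section is purely algebraic. Finite presentability rests on three known ideas: Baumslag's use of the unit $1+u$ \cite{baumslag}, its analogue for modules over nilpotent groups (see Robinson and Strebel \cite{rs}), and Abels's treatment of the corner entry \cite{abels}, which Santos Rego \cite{rego} studies over general rings. Since our matrices mix a ring with a module, we give the whole argument.

\begin{Lem}
\label{lem.order}
The group $\Gamma$ is bi-orderable and solvable of derived length at most three.
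\end{Lem}

\begin{proof}
The matrices in $N$ whose $(1,2)$ and $(3,4)$ entries vanish form an abelian normal subgroup of $N \rtimes T$. The quotient is the direct product of $P$ with $(R \times R) \rtimes (\langle 1+u \rangle \times Q \times Q)$, and both factors are metabelian. This bounds the derived length.

Call a nonzero element of $E$ positive if it takes positive values for large real $v$. The group $P$ preserves this order. Order $R$ and $F$ by the sign of the coefficient of the lowest power of $u$. These orders are preserved by $Q$ and by $P \times Q$ respectively. The subgroup $F_+$ is convex, so $F/F_+$ inherits an order preserved by $P \times \langle 1+u \rangle$. The superdiagonals give a central series of $N/e_{14}(F_+)$ with factors
$$R \oplus F \oplus R, \qquad F \oplus F, \qquad F/F_+,$$
each of which therefore has an order invariant under conjugation by $\Gamma$. The group $T$ is torsion-free nilpotent, hence bi-orderable. The resulting lexicographic order on $\Gamma$ is bi-invariant.
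\end{proof}

\begin{Lem}
\label{lem.fp}
The group $\Gamma$ is finitely presented.
\end{Lem}

\begin{proof}
A nonzero element of $F$ can be written as $u^k(1+u)^{-n}\phi(u)$ with $\phi \in E[u]$ and $\phi(0) \neq 0$, and it lies in $F_+$ exactly when $k \geq 1$. As $\Z[u] = \Z[1+u]$, it follows that $F_+$ is generated by $u$ as a module over $P \times \langle 1+u \rangle$. So $e_{14}(F_+)$ is the normal closure of one element, and it suffices to present $N \rtimes T$.

The polycyclic group $T$ acts on the entries in positions $12$ and $34$ through the homomorphisms $\chi_{ij} = d_i/d_j$ onto $Q$. It acts on those in positions $13$, $23$ and $24$ through the homomorphisms $\chi_{ij} = (\pi, d_i/d_j)$ onto $P \times Q$. Start with a finite presentation of $T$ and add five generators $g_{ij}$, one for each of these positions, standing for $e_{ij}(1)$. We impose finitely many relations, all valid in $N \rtimes T$, and show that the resulting group $\tilde{G}$ maps isomorphically onto $N \rtimes T$.

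\medskip
\noindent \emph{Step 1: the subgroups $X_{ij}$.}
Require $g_{ij}$ to commute with a finite generating set of $\ker \chi_{ij}$. We may then write $\gamma \cdot g_{ij}$ for $\tau g_{ij} \tau^{-1}$, where $\tau \in T$ is any element with $\chi_{ij}(\tau) = \gamma$. Let $X_{ij}$ be the subgroup generated by these conjugates. For each of the five generators $g$, impose
$$(1+u) \cdot g = g\,(u \cdot g).$$

For $g = g_{12}$ and $g = g_{34}$, also impose $[g, u \cdot g] = 1$. The cyclic groups $\langle \gamma \cdot g \rangle$, indexed by $\gamma \in Q \cong \Z^2$, form a triangular family. By Lemma \ref{lem.baum}, $X_{12}$ and $X_{34}$ are abelian.

For all $g, g' \in \{g_{13}, g_{23}, g_{24}\}$, equal or not, impose
$$a \cdot g = g^2, \qquad b \cdot g = g^3, \qquad \sigma \cdot g = g\,(v \cdot g),$$
$$[g, \gamma_0 \cdot g'] = 1 \quad \text{for } \gamma_0 \in \{1, v, u, vu\}.$$
Given $\gamma = (\pi, q) \in P \times Q$, some element of $T$ acts by $\gamma$ on both $g$ and $g'$. Indeed, take $(d_1,d_2,d_3)$ equal to $(1,1,q^{-1})$ for the positions $13, 23$, to $(1,q,1)$ for $23, 24$, and to $(1,q,q^{-1})$ for $13, 24$. Hence $\gamma \cdot g$ commutes with $\gamma\gamma_0 \cdot g'$ for all $\gamma$.

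Identify $(P \times Q)/\langle a,b \rangle$ with $\Z^2 \times \Z^2$, using the bases $v, \sigma$ and $u, 1+u$. For a coset $\xi$, let $B_\xi$ and $B'_\xi$ be generated by the elements $\gamma \cdot g$ and $\gamma \cdot g'$ with $\gamma \in \xi$. For any one $\gamma \in \xi$, the group $B_\xi$ is the increasing union of the cyclic groups $\langle (ab)^{-n}\gamma \cdot g \rangle$, and similarly for $B'_\xi$. So $B_\xi$ commutes with $B'_{\xi\gamma_0}$ for each of the four elements $\gamma_0$. Both families are triangular in each of the two $\Z^2$ variables separately. Applying Lemma \ref{lem.baum} in the first variable and then in the second, we conclude that $X_{13}$, $X_{23}$ and $X_{24}$ are abelian and commute with one another.

Each $X_{ij}$ is now a cyclic module over $\Z[Q]$ or $\Z[P \times Q]$, mapping onto $R$ or $F$. Integral group rings of polycyclic groups are Noetherian \cite{hall}, so finitely many further relations make these five maps isomorphisms. They remain isomorphisms when more valid relations are added. Write $\te_{ij}(\cdot)$ for the element of $X_{ij}$ that maps to $e_{ij}(\cdot)$.

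\medskip
\noindent \emph{Step 2: commutators away from the corner.}
Impose
$$[g_{12}, g_{34}] = [g_{12}, g_{13}] = [g_{24}, g_{34}] = 1,$$
$$[g_{12}, g_{23}] = g_{13}, \qquad [g_{23}, g_{34}] = g_{24}.$$
For each of the five pairs being commuted, the two homomorphisms $\chi_{ij}$ take arbitrary values independently of each other, as $\pi$, $d_2$ and $d_3$ vary. Conjugating by $T$, we find that $X_{12}$ commutes with $X_{34}$ and $X_{13}$, and that $X_{24}$ commutes with $X_{34}$. We also obtain
\begin{equation}
\label{eq.steinberg}
[\te_{12}(r), \te_{23}(\phi)] = \te_{13}(r\phi), \qquad [\te_{23}(\phi), \te_{34}(r)] = \te_{24}(r\phi)
\end{equation}
for $r \in Q$ and $\phi$ in the $(P \times Q)$-orbit of $1$. These elements span $R$ and $F$. Since $X_{13}$ commutes with $X_{12}$ and $X_{23}$, and $X_{24}$ commutes with $X_{23}$ and $X_{34}$, both commutators are biadditive. So \eqref{eq.steinberg} holds for all $r \in R$ and $\phi \in F$.

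\medskip
\noindent \emph{Step 3: the corner.}
No more relations are needed. Conjugate the equation $\te_{24}(r'\phi) = [\te_{23}(\phi), \te_{34}(r')]$ by $\te_{12}(r)$. The identity $[gh,k] = g[h,k]g^{-1}[g,k]$ turns the right-hand side into
$$[\te_{13}(r\phi)\,\te_{23}(\phi), \te_{34}(r')] = \te_{24}(r'\phi)\,[\te_{13}(r\phi), \te_{34}(r')].$$
The last commutator commutes with $X_{24}$, and therefore
\begin{equation}
\label{eq.corner}
[\te_{12}(r), \te_{24}(r'\phi)] = [\te_{13}(r\phi), \te_{34}(r')].
\end{equation}
Define
$$\te_{14}(\phi) = [\te_{13}(\phi), \te_{34}(1)] = [\te_{12}(1), \te_{24}(\phi)].$$
Taking $r' = 1$ and then $r = 1$ in \eqref{eq.corner} gives
$$[\te_{12}(r), \te_{24}(\phi)] = \te_{14}(r\phi) = [\te_{13}(\phi), \te_{34}(r)].$$
The first expression for $\te_{14}(\phi)$ shows that it commutes with $X_{12}$ and $X_{24}$, and the second that it commutes with $X_{13}$ and $X_{34}$. Conjugation by an element of $X_{23}$ fixes $\te_{13}(\phi)$ and multiplies $\te_{34}(1)$ by an element of $X_{24}$, which commutes with both. So it also fixes $\te_{14}(\phi)$. Thus $\te_{14}(\phi)$ is central in the subgroup $\tilde{N}$ generated by the five groups $X_{ij}$, and consequently it is additive in $\phi$.

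All the commutator relations among the elementary matrices of $N$ now hold in $\tilde{N}$. Every element of $\tilde{N}$ is therefore a product of six elements $\te_{12}, \te_{23}, \te_{34}, \te_{13}, \te_{24}, \te_{14}$, in that order. Such a product maps to the identity of $N$ only if all six parameters vanish, so $\tilde{N} \cong N$. Finally, $T$ normalizes $\tilde{N}$ and $\tilde{G} = \tilde{N}T$. Hence $\tilde{G} \cong N \rtimes T$.
\end{proof}

\section{Proof of Theorem \ref{thm.main}}

\begin{proof}[Proof of Theorem \ref{thm.main}]
By Lemmas \ref{lem.order} and \ref{lem.fp}, $\Gamma$ is finitely presented, bi-orderable and solvable of derived length at most three. No nonzero integer lies in $F_+$, so $z = e_{14}(1)$ has infinite order. Set
$$x = e_{12}(1), \qquad y = e_{24}(1), \qquad t = (1,1,u,1) \in T.$$
Then $x_i = e_{12}(u^{-i})$ and $y_j = e_{24}(u^j)$, so that
$$[x_i, y_j] = e_{14}(u^{j-i}).$$
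In $\Gamma$ this equals $z$ when $i = j$ and is trivial when $i < j$. The $x_i$ commute with one another, as do the $y_j$, and $t$, $x$, $y$ centralize all of $e_{14}(F)$. As $\Gamma$ is solvable, $(t,x,y)$ is a Heisenberg triple. The commuting elements $a,b \in P$ conjugate $z$ to $z^2$ and $z^3$, and all conjugates of $z$ under $\langle a,b \rangle$ lie in $e_{14}(F)$. These properties pass to the image of $\Gamma$ under any homomorphism to $\diff$.

In $P$ we have $a^{j^2} = [\sigma^j, v^j]$. Writing $n = j^2 + i$ with $0 \leq i \leq 2j$, we see that $a^{\pm n}$ has word length $O(\sqrt{n})$ in $\sigma$ and $v$. In any $C^1$ action on $M$ it follows that $\Lip(a^{\pm n}) \leq e^{C\sqrt{n}}$ for some $C$. Theorem \ref{thm.crit} now shows that $z$ acts with finite order.

Finally, $\Gamma$ is not metabelian, since by \cite{remes, levich} it would then act faithfully on a projective space. So its derived length is exactly three.
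\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.lip}]
A countable left-orderable group acts faithfully on $[0,1]$ by homeomorphisms fixing the endpoints. By a theorem of Deroin, Kleptsyn and Navas \cite[Th\'eor\`eme D]{dkn}, any countable group of homeomorphisms of $[0,1]$ is conjugate to a group of bi-Lipschitz homeomorphisms. Embed $S^{d-1} \times [0,1]$ smoothly in $M$, let $\Gamma$ act in this way on the second factor, and extend by the identity.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.vol}]
Let $\xi_i = (\alpha, 0) \in \Delta$, where $\alpha$ is the $i$th basis vector, so that $\tau\xi_i\tau^{-1} = \xi_{i+1}$. The commutator $[\xi_0, \xi_1] = (0,1)$ is central and of infinite order, and $\xi_i$ commutes with $\xi_j$ when $|i-j| \geq 2$. Thus $(\tau^2, \xi_0, \xi_1)$ is a Heisenberg triple. By Theorem \ref{thm.fix}, in any $C^1$ action on $M$ a positive power of $[\xi_0, \xi_1]$ fixes the support of every invariant probability measure pointwise. If the support is all of $M$, the action is not faithful.
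\end{proof}

\end{document}
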